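\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,mathtools,amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}

\newcommand\grad{\nabla}
\let\d\relax
\newcommand\d{\partial}
\let\div\relax
\DeclareMathOperator\div{div}
\DeclareMathOperator\Per{Per}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\sgn{sgn}
\newcommand\T{\mathbb T}
\newcommand\R{\mathbb R}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[An almost lossless inverse cascade]{An almost lossless inverse cascade in the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

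\begin{document}

\begin{abstract}
We construct smooth global solutions of the unforced Navier--Stokes equations on the torus that carry all but an arbitrarily small fraction of their energy from frequency $K$ to frequency $1$. The energy required is only a power of $\log K$, which in two dimensions is optimal up to the exponent. This locates the regularity at which a~priori control of solutions ends. In every dimension $d\geq2$ and for $2\leq q<\infty$, the $B^s_{q,r}$ norm of the data controls the solution if $s>\frac2q-1$, and does not control it even as a distribution if $s<\frac2q-1$. In particular, the energy inequality has no substitute in $H^{-s}$ for any $s>0$. The solutions consist of three rings of viscous vortices, which are driven outward by a small dipole scattering among them.
\end{abstract}

\maketitle

\section{Introduction}

We study smooth, mean-zero solutions of the Navier--Stokes equations
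\begin{equation}\label{nse}
\d_tu-\Delta u+u\cdot\grad u+\grad\Pi=0,\qquad \div u=0,\qquad u(x,0)=u^0(x)
\end{equation}
on $\T^d=(\R/2\pi\mathbb Z)^d$, $d\geq2$. The weakest a~priori estimate that one can reasonably ask of a norm $X$ is that bounded sets of data produce solutions that stay bounded as distributions:
\begin{equation}\label{E}
\sup_{0<t<T}\|u(t)\|_{H^{-m}}\leq f(\|u^0\|_X)\tag{E}
\end{equation}
for some $m$, some non-decreasing $f$, and all smooth solutions on $[0,T)$ with $T\leq1$. A bound of this kind is the starting point for constructing weak solutions by compactness. For $X=L^2$ it is the energy inequality, on which Leray's theory \cite{Leray} rests. It therefore holds whether or not solutions blow up.

Palasek \cite{P} showed that \eqref{E} fails for $X=BMO^{-1}(\T^3)$, and even for $B^{-1}_{\infty,1}$. His data oscillate at a high frequency $K$, and an inverse cascade produces a large flow at frequency $1$. That cascade is very inefficient: the initial energy is of order $K^2$, and almost all of it is dissipated on the way. To find out how close to $L^2$ the estimate \eqref{E} can fail, one must find out how efficient an inverse cascade can be. Cheskidov, Dai, and Palasek \cite[Conjecture 1.5]{CDP2} conjecture that in three dimensions a fixed amount of energy can descend from infinite frequency.

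We show that a cascade can be almost perfectly efficient, over a range of scales that is exponentially large in a power of the Reynolds number. The velocity keeps the shape of the compactly supported swirl
\[
U(x)=\frac{x^\perp}{|x|^2}\Big(\mathbf 1_{\{1/2<|x|^2<1\}}-\mathbf 1_{\{1<|x|^2<3/2\}}\Big),\qquad \|U\|_{L^2(\R^2)}^2=\pi\log3,
\]
while its length scale grows from $1/K$ to $1$.

\begin{thm}\label{main}
There is an absolute constant $C_0$ with the following property. For every $\delta>0$ and all sufficiently large $K$, there are numbers $A,\kappa\in[\log K,(\log K)^{C_0}]$ and smooth, divergence-free, mean-zero data on $\T^2$ with
\begin{equation}\label{data}
\|P_Nu^0\|_{L^q}\leq(\log K)^{C_0}N^{1-\frac2q}\min\Big\{\frac NK,\frac KN\Big\}\qquad\forall N\in2^{\mathbb N},\ q\in[1,\infty],
\end{equation}
whose global smooth solution satisfies
\begin{equation}\label{profile}
\Big\|u(t)-\frac A{\ell(t)}U\Big(\frac\cdot{\ell(t)}\Big)\Big\|_{L^2(\T^2)}\leq\delta A\qquad\forall t\in[0,T].
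\end{equation}
Here $T\sim\kappa^{-1}$, and $\ell:[0,T]\to(0,1]$ is continuous with
\[
\ell(0)=K^{-1},\qquad\ell(T)=1,\qquad\ell(t)^2\sim K^{-2}+\kappa t.
\]
\end{thm}

The $L^2$ norm of $\ell^{-1}U(\cdot/\ell)$ does not depend on $\ell$, so only a fraction $O(\delta)$ of the energy is lost. A planar solution is also a solution on $\T^d$ for every $d$, and we obtain the threshold for \eqref{E}.

\begin{cor}\label{threshold}
Let $d\geq2$.
\begin{enumerate}[\hspace{.2in}1.]
\item There are global smooth solutions $u_K$ on $\T^d$, times $T_K\to0$, and a fixed smooth field $\phi$ such that $\int u_K(T_K)\cdot\phi\,dx\to\infty$, while
\[
\|u_K^0\|_{B^s_{q,1}}\to0\qquad\text{for all }q\in[1,\infty]\text{ and }s<\tfrac2q-1.
\]
Also $\|(\log(2+|\grad|))^{-C_0-1}u_K^0\|_{L^2}\to0$. Hence \eqref{E} fails for all of these norms. In particular it fails for $H^{-s}$ with any $s>0$, and for $L^q$ with any $q<2$.
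\item If $2\leq q<\infty$ and $s>\frac2q-1$, then \eqref{E} holds for $X=B^s_{q,\infty}$ with $m=1$.
\end{enumerate}
\end{cor}

The second part is Calder\'on's splitting argument \cite{Cal}, in the form used for Besov spaces in \cite{AB}. We include it to show that the first part is sharp. The line $s=\frac2q-1$ joins Leray's positive result at $q=2$ to Palasek's negative result at $q=\infty$. When $d\geq3$ and $q<\infty$ it lies strictly below the scaling line.

In two dimensions, the logarithm in Theorem~\ref{main} cannot be removed.

\begin{cor}\label{exponential}
There are $c,C>0$ such that every smooth solution on $\T^2$ obeys
\[
\sup_{t>0}\|u(t)\|_{\dot H^{-1/2}}\leq\exp(C\|u^0\|_2^2)\|u^0\|_{\dot H^{-1/2}},
\]
and some solutions of arbitrarily large energy obey
\[
\sup_{t>0}\|u(t)\|_{\dot H^{-1/2}}\geq\exp(\|u^0\|_2^c)\|u^0\|_{\dot H^{-1/2}}.
\]
\end{cor}

\begin{remark}
After normalizing the energy to one, Theorem~\ref{main} moves it from frequency $K$ to frequency $1$ at a viscosity $\nu\gtrsim(\log K)^{-C_0}$. This is a finite version of the conjecture in \cite{CDP2}, with a logarithmic loss. We do not prove the conjecture itself, which concerns a fixed viscosity. By Corollary~\ref{exponential}, that would need a flow that is not planar.
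\end{remark}

\subsection{Inverse cascades and vortex dynamics}

Growth through the transfer of energy to low frequencies goes back to the norm inflation theorem of Bourgain and Pavlovi\'c \cite{BP}. Iterating such transfers led to non-uniqueness from critical data \cite{CP}, to the norm growth in \cite{P}, and to an infinite cascade starting from smooth data \cite{CDP1}. See also \cite{CH}. In the cascades of \cite{BP,P,CDP1}, a wave at frequency $N$ has amplitude about $N$, fills most of the torus up to logarithms, and acts on lower frequencies while viscosity destroys it. This gives smallness of the data only for $s\leq-1$. In the dyadic model of \cite{CDP2} it corresponds to intermittency parameter $\alpha=1$. That paper also treats the energy-critical value $\alpha=2$ for the model, and finds a cascade whose energy diverges at least like a power of a logarithm. Theorem~\ref{main} gives finite cascades in this regime for the equations themselves.

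Norm inflation in supercritical spaces, meaning growth of the same norm in which the data are small, is proved in \cite{Luo,CX}. It does not by itself contradict \eqref{E}. Neither does blow-up from finite-energy data, for which we refer to \cite{LR} and the references there, nor the non-uniqueness of Leray--Hopf solutions \cite{HWY,HQSZ}, since those solutions obey the energy bound.

That a freely decaying planar flow should move to larger scales at nearly constant energy was proposed by Batchelor \cite{Bat}. Expanding configurations of concentrated vortices are constructed for the Euler equations in \cite{Zb,DPMP}, following self-similar motions of point vortices. Such motions have non-zero total circulation, so the velocity is present at all large scales from the start and they cannot serve here. The approximation of viscous flows by point vortices is due to Marchioro \cite{Mar} and Gallay \cite{G11}. See \cite{DoG} for a long-time result on a dipole, and \cite{DnG} for a vortex in an external flow, where enhanced dissipation is also used.

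\subsection{Idea of the construction}

Place $n$ vortices on each of three concentric circles of radii $R_1<R_2<R_3$, with circulations proportional to $1,-2,1$. If $R_1^2:R_2^2:R_3^2=1:2:3$, the total circulation, impulse, and angular impulse vanish, and the velocity is close to a multiple of $U$. The energy is proportional to $n^2\log(R_3/R_1)$ and is stored in the irrotational flow between the circles. Viscosity acts only in the cores, and removes an amount of order $n$ each time they double in size. The rings therefore have enough energy to expand through about $n$ dyadic scales.

Left alone, the rings only rotate. To make them expand, we add a small and very fast dipole, the \emph{messenger}. It flies straight until it passes close to a vortex. There it can be turned through any angle, depending on the impact parameter, and the vortex recoils. The messenger thus carries angular impulse from one ring to another. Scattering is so sensitive that the messenger's initial direction can encode any itinerary among the vortices. We choose an itinerary that pushes the rings outward, keeps the messenger at the right size, and suppresses the instabilities of the rings. All of this is contained in one real parameter of the initial data.

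A fast particle shuttling between slow ones also drives Xia's non-collision singularity \cite{Xia}, and steering slow variables through a chaotic subsystem is the idea of Gelfreich and Turaev \cite{GT}. Control of point vortices by one externally prescribed vortex is studied in \cite{DG}.

It remains to show that an exact viscous solution follows the point vortices through a huge number of collisions. We do not compare it with a fixed trajectory, since errors would grow far too fast. We prove instead that the centers of its vortices solve the point vortex system up to a remainder that is small \emph{together with its derivative in the parameter}. The itinerary is then imposed directly on the family of viscous solutions.

\subsection{Notation and estimates for the Oseen vortex}\label{notation}

We write $P_N$ for the Littlewood--Paley projections and $\|u\|_{B^s_{q,r}}=\|N^s\|P_Nu\|_q\|_{\ell^r}$. The symbols $\lesssim$, $\sim$, and $O(\cdot)$ hide absolute constants. We identify $\R^2$ with $\mathbb C$, so that $x^\perp=ix$, and write $v[w]$ for the Biot--Savart velocity of $w$ on $\R^2$.

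Let $G(\xi)=\frac1{4\pi}e^{-|\xi|^2/4}$ and $\cX=L^2(\R^2,G^{-1}d\xi)$. Let $\cY\subset\cX$ have norm $\|w\|_\cY=\|\grad w\|_\cX+\|\langle\xi\rangle w\|_\cX$, and let $\cY^*$ be its dual for the pairing of $\cX$. Define
\[
\mathcal Lw=\Delta w+\tfrac12\xi\cdot\grad w+w,\qquad\Lambda w=v[G]\cdot\grad w+v[w]\cdot\grad G.
\]
Let $\cX_\perp\subset\cX$ consist of the functions whose circular averages and first moments vanish. We use three known facts.
\begin{enumerate}[\hspace{.1in}(O1)]
\item (Gallay--Wayne \cite{GW}.) If $\int w=0$, then $-\langle\mathcal Lw,w\rangle_\cX\gtrsim\|w\|_\cY^2$. The operator $\Lambda$ is skew-symmetric in $\cX$ and vanishes on radial functions. Both operators commute with rotations and preserve $\cX_\perp$.
\item (Gallay \cite{G18}, using the resolvent bound of Li--Wei--Zhang \cite{LWZ}.) For $|\alpha|\geq1$ and $\tau\geq0$,
\[
\|e^{\tau(\mathcal L-\alpha\Lambda)}\|_{\cX_\perp\to\cX_\perp}\lesssim|\alpha|^{2/3}e^{-c|\alpha|^{1/3}\tau}.
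\]
\item (Gallay \cite{G11}.) If $Q$ is a homogeneous harmonic polynomial of degree at least $2$, then $\Lambda W=\grad^\perp Q\cdot\grad G$ has a solution $W\in\cY\cap\cX_\perp$, depending linearly on $Q$.
\end{enumerate}

Theorem~\ref{main} is proved in \S\ref{proof}. We steer the point vortices in \S\ref{principal}, pass to the Navier--Stokes equations in \S\ref{full}, and conclude in \S\ref{final}. The corollaries are proved in \S\ref{corollaries}. Appendix~\ref{appendix} contains two elementary lemmas.

\section{Proof of Theorem~\ref{main}}\label{proof}

\subsection{Construction of the principal part}\label{principal}

Set
\[
n=\lceil(\log K)^2\rceil,\quad\epsilon=n^{-1},\quad\rho=n^{-a},\quad b=\rho^5,\quad\Gamma=n^{a'},\quad\kappa=\Gamma n^{-3},\quad L=K\sqrt\kappa.
\]
Here $a$ is a large absolute constant, $a'$ is large depending on $a$, and $K$ is taken large last. All $o(1)$ terms refer to $K\to\infty$ and are uniform in everything else. In this subsection, the exponent in a factor $n^C$ is independent of both $a$ and $a'$.

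We work on the torus $(\R/2\pi L\mathbb Z)^2$, start at time $t=1$, and rescale at the end. On this torus a vortex of circulation $2\pi$ induces the velocity
\[
\mathcal K(x)=i/\bar x+L^{-1}\mathcal R(x/L).
\]
The field $\mathcal R$ is odd, and on $\{|x|<2\pi\}$ it is the sum of a rigid rotation and the conjugate of a holomorphic function.

There are $3n$ \emph{ring vortices}, indexed by $j=(k,m)\in\{1,2,3\}\times\mathbb Z/n\mathbb Z$. Their strengths $\gamma_j$ are $1,-2,1$ for $k=1,2,3$. The messenger consists of two more vortices $z_\pm$ with strengths $\gamma_\pm=\pm\epsilon$. Vortex $j$ has circulation $\alpha_j=2\pi\Gamma\gamma_j$, and $\sum\alpha_j=0$. The initial positions depend on a parameter $\lambda\in[0,4\pi]$:
\begin{equation}\label{initial}
z_{k,m}(1)=\sqrt{k\kappa/2}\,e^{2\pi im/n},\qquad z_\pm(1)=z_{2,0}(1)+\sqrt\kappa\,(\rho\pm\tfrac i2\epsilon b)e^{i\lambda}.
\end{equation}

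\begin{define}\label{family}
A configuration is \emph{separated} at time $t$ if $|z_j|<\frac32L$ and $|z_j-z_l|>b^2\sqrt{\kappa t}$ for all $j\neq l$, the messenger included. A \emph{vortex family} is a family of trajectories $z(t,\lambda)$ that start from \eqref{initial} and continue up to the first time at which separation fails. Before that time they are required to be $C^1$ in $\lambda$ and to satisfy
\begin{gather}
\dot z_j=\Gamma\sum_{l\neq j}\gamma_l\mathcal K(z_j-z_l)+t^{-1/2}r_j,\label{pv}\\
|r_j|\leq\Gamma^{-1/3},\qquad|\d_\lambda r_j(t)|\leq\Gamma^{-1/3}\sup_{1\leq t'\leq t}\max_l\frac{|\d_\lambda z_l(t')|}{\sqrt{t'}}.\label{remainder}
\end{gather}
\end{define}

We split the positions $z\in\mathbb C^{3n}$ of the ring vortices orthogonally as $z=z^\circ+\eta$, where $z^\circ$ consists of three regular polygons:
\[
z^\circ_{k,m}=e^{2\pi im/n}Z_k,\qquad Z_k=\frac1n\sum_me^{-2\pi im/n}z_{k,m},\qquad R_k=|Z_k|.
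\]
We give $\mathbb C^{3n}$ its real inner product and Euclidean norm. The goal of this subsection is the following.

\begin{proposition}\label{steering}
Every vortex family has a member that remains separated until $R_2$ reaches $L$. Up to that time,
\[
R_2(t)^2\sim\kappa t,\qquad|z_{k,m}(t)|=\big(\sqrt{k/2}+o(1)\big)R_2(t).
\]
\end{proposition}

\subsubsection{The messenger}

Fix a length $R\leq1.1L$, independent of $\lambda$, and consider times with $\kappa t\sim R^2$. We measure positions in units of $R$ and use the time variable $s=\Gamma t/(bR^2)$. Describe the messenger by
\[
z_*=\tfrac12(z_++z_-),\qquad p=\frac{z_+-z_-}{i\epsilon b}.
\]
Let $S(x)=-i\sum\gamma_j/(x-z_j)$, summed over the ring vortices. The planar part of \eqref{pv} is
\begin{equation}\label{system}
\begin{gathered}
\d_sz_*=\frac1{\bar p}+\frac b2\,\overline{S(z_+)+S(z_-)},\qquad\d_s\bar p=-bp\,\frac{S(z_+)-S(z_-)}{z_+-z_-},\\
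\d_s\bar z_j=-ib\sum_{l\neq j}\frac{\gamma_l}{z_j-z_l}+\frac{\epsilon^2b^2p}{(z_j-z_+)(z_j-z_-)},
\end{gathered}
\end{equation}
where $j,l$ now run over the ring vortices. The field $\mathcal R$ adds terms that are $O(n^Cb)$ in $C^1$. The remainders $r_j$ add terms of size $O(\Gamma^{-1/3})$, whose $\lambda$-derivatives are $O(\Gamma^{-1/3}Y)$, where
\[
Y(t)=\sup_{t'\leq t}\max_l\frac{|\d_\lambda z_l(t')|}{\sqrt{\kappa t'}}
\]
is computed in the original units, over all vortices. We take $a'$ so large that $\Gamma^{-1/3}\leq b^3$.

Near a ring vortex $z_l$ of strength $\gamma$, we use the variable
\[
\zeta=\sigma+i\beta=(z_*-z_l)\bar p/b
\]
and the time $s/b$. If we keep only the field of $z_l$, hold $z_l$ fixed, and let $\epsilon\to0$, then \eqref{system} becomes
\begin{equation}\label{model}
\dot\zeta=1-\frac{2\gamma\beta|p|^2}{|\zeta|^2},\qquad\dot{\bar p}=-\frac{i\gamma|p|^2}{\zeta^2}\,\bar p.
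\end{equation}
The impact parameter $\beta$ is conserved. If $\gamma\beta<0$, then $\dot\sigma\geq1$.

\begin{lem}\label{scattering}
Let $\gamma\beta<0$. A solution of \eqref{model} with $|p(-\infty)|=1$ has $|p|$ bounded above and below, and $p(+\infty)=e^{i\Theta(\beta)}p(-\infty)$. There is a compact interval $B_\gamma\subset\{\beta:\gamma\beta<0\}$ on which $\Theta$ is smooth, $\Theta'\neq0$, and $\Theta$ varies by exactly $4\pi$.
\end{lem}

The proof is in Appendix~\ref{appendix}. We next describe a family of messengers that have just left a vortex in all directions.

\begin{define}\label{fan}
A compact interval $I$ of parameters is a \emph{fan at the ring vortex $j$}, at time $t$, if its trajectories are separated up to $t$ and the following hold on $I$ at that time.
\begin{enumerate}[\hspace{.1in}(F1)]
\item $\big||p|-1\big|\leq\frac1{10}$ and $|z_*-z_j-\rho p|\leq\rho/10$.
\item $y\coloneqq\d_\lambda\arg p$ does not vanish, and $\arg p$ varies by at least $3\pi$.
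\item $|\d_\lambda p|\leq2|y|$ and $Y\leq|y|$. The $\lambda$-derivatives of $z_*$ and of each ring vortex are at most $\sqrt\rho\,|y|$.
\item The position of each ring vortex varies by at most $n^2b$ over $I$.
\end{enumerate}
\end{define}

By \eqref{initial}, $[0,4\pi]$ is a fan at $(2,0)$ at time $1$, with $R=\sqrt\kappa$. In a fan at $j$ we add the impulse of the messenger to the vortex that it has just left:
\[
\hat z_j=z_j+i\epsilon^2bp/\gamma_j,\qquad\hat z_l=z_l\quad(l\neq j).
\]

Let $z^\circ$ be a polygon configuration with radii $\sqrt{k/2}+o(1)$. A \emph{link} of $z^\circ$ is either a pair of neighbors on one ring, or a pair of vertices on adjacent rings whose arguments differ by at most $\frac15$. Since $\cos\frac15>\sqrt{2/3}$, a segment of the second kind meets both circles transversally and lies between them. So every link has length $\gtrsim1/n$ and stays at distance $\gtrsim1/n$ from all other vertices. For a link $E=\{j,l\}$, let $D_E\in\mathbb C^{3n}$ have the two non-zero entries
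\begin{equation}\label{kick}
(D_E)_j=\frac{i\epsilon^2b}{\gamma_j}\frac{z^\circ_j-z^\circ_l}{|z^\circ_j-z^\circ_l|},\qquad(D_E)_l=\frac{i\epsilon^2b}{\gamma_l}\frac{z^\circ_l-z^\circ_j}{|z^\circ_l-z^\circ_j|}.
\end{equation}

\begin{lem}\label{flight}
Let $I$ be a fan at $j$. Suppose that on $I$ we have $|p|=1+O(n^C\rho)$ and $|z-z^\circ|\leq3\rho$, for one fixed $z^\circ$ as above. Let $E=\{j,l\}$ be a link. Then, after a time $\Delta s=(1+o(1))|z_j^\circ-z_l^\circ|$, a subinterval of $I$ is a fan at $l$. On this subinterval, the change in $\hat z$ is
\begin{equation}\label{increment}
\Delta\hat z_{k,m}=i\Omega_k\,b\,\Delta s\,\hat z_{k,m}+(D_E)_{k,m}+O(n^C\rho b),
\end{equation}
where the $\Omega_k$ are real and $O(n)$. During the flight each ring vortex moves by $O(n^Cb)$.
\end{lem}

\begin{proof}
Start the clock at $s=0$, put $d=|z_j^\circ-z_l^\circ|$, and define $\zeta$ relative to $z_l$.

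\emph{Aiming.} On $I$, the argument of $z_l-z_*$ is constant up to $O(n\rho)$, and its derivative is $O(n\sqrt\rho\,|y|)$. By (F2), there is a subinterval on which $p$ points toward $z_l$ and $b\beta$ runs through $[-\rho^2,\rho^2]$. On it,
\begin{equation}\label{aim}
b\,\d_\lambda\beta=(1+o(1))\,d\,y,\qquad b\,\d_\lambda\sigma=O(d|y|).
\end{equation}
On this subinterval $\arg p$ varies by $O(n\rho^2)$. By (F3), so do $p$ and all positions. Hence $b\sigma=-s_0+O(n\rho^2)$ for a constant $s_0=(1+o(1))d$.

\emph{Free flight.} As long as the messenger is at distance $\gtrsim\rho$ from the ring vortices, the equations reduce to
\[
\d_sz_*=1/\bar p,\qquad\d_sp=0,\qquad\d_sz_{k,m}=0.
\]
The errors are $O(n^Cb\rho^{-2})=O(n^C\rho^3)$ in size and $O(n^Cb\rho^{-3})=O(n^C\rho^2)$ in $C^1$, apart from the much smaller remainders. By (F1) and the geometry of links, the distance condition persists for $0\leq s\leq s_0-\rho$. The reduced equations preserve $b\zeta-s$. By Gr\"onwall's inequality, \eqref{aim} therefore still holds at $s=s_0-\rho$. At that time $\sigma=-(1+o(1))\rho/b$, and $b\beta$ covers $[-\rho^2/2,\rho^2/2]$.

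Restrict to the subinterval on which $\beta\in B_{\gamma_l}$ at this time, and let $y_1$ be the value of $\d_\lambda\beta$ at this time. Then $|y|\lesssim nb|y_1|$. Thus $\d_\lambda\sigma=O(|y_1|)$, while $Y$ and the derivatives of $p$ and of the positions are $O(nb|y_1|)$.

\emph{Scattering.} For $|s-s_0|\leq\rho$, use the time $s/b$ and the unknowns $\zeta$, $p$, and $z_{k,m}$. Expand \eqref{system} in $z_+-z_-=i\epsilon bp$. The equations for $\zeta$ and $p$ become \eqref{model}, with an error whose size and first derivatives are
\begin{equation}\label{near}
O(\epsilon^2|\zeta|^{-2}+n^Cb).
\end{equation}
The first term accounts for the size of the dipole and the recoil of $z_l$. The second accounts for $\mathcal R$ and for the other vortices, which are at distance $\gtrsim1/n$. The right-hand sides of the equations for the $z_{k,m}$ obey \eqref{near} with an extra factor $b$. The remainders $r_j$ again contribute much less.

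Along \eqref{model} we have $\dot\sigma\geq1$ and $|\zeta|\geq|\beta|\gtrsim1$. Hence \eqref{near} has time integral $O(\epsilon^2+n^C\rho)=o(1)$. The first and second derivatives of the vector field in \eqref{model} are $O(|\zeta|^{-2})$, which has bounded integral. By Gr\"onwall's inequality, $(\zeta,p)$ stays within $o(1)$ of the solution of \eqref{model} with the same initial value, and the $\lambda$-derivatives stay within $o(|y_1|)$. Also $\d_\lambda z_{k,m}=O(nb|y_1|)$ throughout.

For \eqref{model}, we may use $\sigma$ as the independent variable. Then $dp/d\sigma$ and its derivatives are $O(\langle\sigma\rangle^{-2})$. So the map from the initial to the final value of $p$ converges in $C^1$ to the scattering map as the endpoints tend to $\mp\infty$. At $s=s_0+\rho$ we conclude that
\begin{gather*}
p=e^{i\Theta(\beta)}p(s_0-\rho)+o(1),\qquad\d_\lambda p=\big(i\Theta'(\beta)p+o(1)\big)y_1,\\
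\zeta=(1+o(1))\rho/b,\qquad\d_\lambda\zeta=O(|y_1|).
\end{gather*}
Since $z_*-z_l=b\zeta/\bar p$, we have $\d_\lambda z_*=O(\rho|y_1|)$ throughout the scattering. With Lemma~\ref{scattering}, this gives (F1)--(F4) at $l$, each with room to spare. All mutual distances remain $\gtrsim\epsilon b$, so the trajectories stay separated.

\emph{Recoil.} The exact polygons induce on one of their own vertices the velocity $i\Omega_kz^\circ_{k,m}+O(ne^{-cn})$, with $\Omega_k$ real. This follows from $\sum_m(x-e^{2\pi im/n}Z)^{-1}=nx^{n-1}/(x^n-Z^n)$. Next consider, in the original units,
\[
\Phi(x)=\sum_l\gamma_lL^{-1}\mathcal R\big((x-z_l)/L\big),
\]
summed over all vortices. For exact polygons, expand $\mathcal R$ in harmonic polynomials of $z_l$. The constant term cancels by neutrality, and the degrees $1,\dots,n-1$ cancel by symmetry. Therefore, for the actual configuration,
\begin{equation}\label{Phi}
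R|\Phi|+R^2|\grad\Phi|\leq n^C\rho\qquad\text{on }\{|x|\leq\tfrac32L\}.
\end{equation}
So the ring vortices and $\Phi$ produce the rotation in \eqref{increment}, up to $O(n^C\rho b)$.

The messenger moves each ring vortex other than $z_l$ by $O(b^2\rho^{-2})$. Its interaction with $z_l$ cancels in the equation for
\[
\gamma_lz_l+\epsilon(z_+-z_-)=\gamma_lz_l+i\epsilon^2bp,
\]
and the other fields change $\epsilon^2bp$ by $O(n^Cb^2\rho^{-2})$. Apart from the rotation and these errors, the only effect on $\hat z$ is therefore that the initial impulse $i\epsilon^2bp(0)$ passes from $j$ to $l$. Since $p(0)=(z_l^\circ-z_j^\circ)/d+O(n^C\rho)$, this is the vector $D_E$.
\end{proof}

\subsubsection{The itinerary}

The next lemma, also proved in Appendix~\ref{appendix}, says that any asymmetry can be reduced by flying along a suitable link.

\begin{lem}\label{rigidity}
Let $z^\circ$ be as above. Suppose $\eta$ is orthogonal to all polygon configurations and $|\sum_j\gamma_j\eta_j|\leq|\eta|$. Then some link $E$ satisfies $\langle\eta,D_E\rangle\leq-n^{-C}b|\eta|$.
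\end{lem}

\begin{proof}[Proof of Proposition~\ref{steering}]
In the original units, define
\[
\Psi=\frac{n+1}2\log R_3+\Big(2+\frac{\epsilon^2}n\Big)\log R_2-\frac{n-1}2\log R_1,
\]
and let $\Psi_0$ be its value on the initial polygons. We group the flights into \emph{tours}. A tour consists of at most $6n$ flights and begins and ends with a fan at $(2,0)$. At the start of each tour we select a reference member of the fan, and take its value of $R_2$ as the unit $R$. We show by induction that at the start of every tour, for every member of the fan,
\begin{equation}\label{invariant}
|\eta|\leq\rho R,\qquad|\Psi-\Psi_0|\leq\rho,\qquad R^2\sim\kappa t,
\end{equation}
where $\eta$ and $\Psi$ are computed from $\hat z$. This is true initially. We continue as long as $R\leq1.05L$.

During a tour, the ring vortices move by $O(n^Cb)R$. So the first two bounds persist throughout the tour with $2\rho$ in place of $\rho$, for both $z$ and $\hat z$. For the same reason, the change of unit between tours preserves the fan conditions.

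\emph{Conservation laws.} We first check the hypotheses of Lemma~\ref{flight} at each fan. Consider
\[
P=\sum\gamma_jz_j,\qquad J=\sum\gamma_j|z_j|^2,\qquad H=-\sum_{j<l}\gamma_j\gamma_l\log|z_j-z_l|,
\]
with the messenger included. All three are conserved by the planar point vortex system, and $P$ is unaffected by the odd field $\mathcal R$. By \eqref{Phi}, \eqref{remainder}, and $R^2\sim\kappa t$,
\[
|\dot P|\lesssim n\Gamma^{-1/3}t^{-1/2},\qquad|\dot J|\leq n^C\rho\kappa,\qquad|\dot H|\leq n^C\rho/t.
\]
For the last bound we used that $\Phi$ changes each $\log|z_j-z_l|$ at a rate at most $\Gamma\|\grad\Phi\|_\infty$. Since $\log t\lesssim\sqrt n$, integration gives
\begin{equation}\label{conserved}
|P|\lesssim bR,\qquad|J|\leq n^C\rho R^2,\qquad|H(t)-H(1)|\leq n^C\rho.
\end{equation}

For exact polygons, the sum of $\log|z_j-z_l|$ over pairs within ring $k$ is $\frac n2\log(nR_k^{n-1})$. The sum over pairs from rings $k<k'$ is $n\log|Z_{k'}^n-Z_k^n|=n^2\log R_{k'}+O(ne^{-cn})$. In a fan, the messenger is at distance $\gtrsim\rho R$ from the ring vortices, and $|z_+-z_-|=\epsilon bR|p|$. Therefore
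\begin{equation}\label{H}
H=n\Psi+\epsilon^2\log(\epsilon b|p|)-3n\log n+O(n^C\rho).
\end{equation}
With \eqref{invariant} and \eqref{conserved}, this gives $|p|=1+O(n^C\rho)$.

Next, $\Psi-\frac n2\log(R_3/R_1)$ has changed by only $O(\log K)=o(n)$ since time $1$. So $R_3/R_1=\sqrt3+o(1)$. The bound on $J$ gives $R_1^2-2R_2^2+R_3^2=o(R^2)$. Hence $R_k=(\sqrt{k/2}+o(1))R$. Thus Lemma~\ref{flight} applies to every flight of the tour, with $z^\circ$ the polygon part of the reference member at its start.

\emph{The tour.} We return to the unit $R$. Call ring $1$ \emph{active} if $\Psi\geq\Psi_0$ for the reference member, and otherwise call ring $3$ active. Choose offsets $m_1,m_3$ so that $\arg z^\circ_{2,m}-\arg z^\circ_{k,m+m_k}$ is $\frac16+O(1/n)$ for the active ring and $O(1/n)$ for the other. For $m=0,\dots,n-1$ in turn, fly along
\[
(2,m)\to(1,m+m_1)\to(2,m)\to(3,m+m_3)\to(2,m)\to(2,m+1).
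\]
This walk visits every ring vortex. If $|\eta|\geq\rho/2$ for the reference member, we insert one round trip along the link $E_*$ given by Lemma~\ref{rigidity}. That lemma applies because $\sum\gamma_j\eta_j=P=O(b)$.

Now sum \eqref{increment} over the tour. A rotation of a ring changes neither $R_k$ nor $|\eta|$. The walk without the inserted trip is invariant under $m\mapsto m+1$, so the sum of its vectors $D_E$ is a polygon configuration and does not affect $\eta$. If the trip is inserted, then by (F4), for every member of the fan,
\[
\Delta|\eta|^2=4\langle\eta,D_{E_*}\rangle+O(n^C\rho^2b)\leq-n^{-C}\rho b.
\]
This decrease outweighs the change of unit, whose effect is $O(n^C\rho^2b)$. If the trip is not inserted, then $|\eta|\leq\rho/2+O(n^Cb)$ at the end. So the first bound in \eqref{invariant} is preserved.

By \eqref{kick}, a round trip from a vertex $l$ of ring $2$ to a vertex $j$ of ring $1$ or $3$ changes $|z_j|^2$, to leading order, by
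\[
4\epsilon^2b\,\frac{\im(\overline{z_j^\circ}z_l^\circ)}{|z_j^\circ-z_l^\circ|}.
\]
The inserted trip changes each $Z_k$ by $O(\epsilon^2b/n)$. Over the tour, then, the radius of the active ring increases by an amount $\sim\epsilon^2b$. The other one of $R_1,R_3$ changes by $O(\epsilon^2b/n)$, and $R_2$ changes by $O(\epsilon^2b)$. So $\Psi$ changes by an amount $\sim n\epsilon^2b$, downward if ring $1$ is active and upward otherwise. Since $\Psi$ varies by only $O(n^Cb)$ over the fan, the second bound in \eqref{invariant} is preserved.

In the original units, a tour lasts for a time $\sim nbR^2/\Gamma$ and increases $R_1^2+R_3^2$ by an amount $\sim\epsilon^2bR^2$. The ratio is $\sim\epsilon^2\Gamma/n=\kappa$. Since $R_1^2+R_3^2=(2+o(1))\kappa$ at time $1$, summing over the tours gives the third bound in \eqref{invariant}, with absolute constants.

After finitely many tours we have $R>1.05L$. Any member of the last fan has the stated properties.
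\end{proof}

\subsection{Construction of the full solution}\label{full}

From now on, the exponent in $n^C$ may depend on $a$, but not on $a'$. Write $\Per$ for periodization. For each $\lambda$, let $u$ be the global smooth mean-zero solution on $(\R/2\pi L\mathbb Z)^2$ with vorticity
\begin{equation}\label{omega1}
\omega(x,1)=\sum_j\alpha_j\Per G(x-z_j(1)).
\end{equation}
It depends smoothly on $\lambda$. We decompose it as
\begin{equation}\label{decomposition}
\omega=\sum_j\alpha_j\Per f_j+g,\qquad f_j(x,t)=\frac1t(G+w_j)(\xi,\tau),\quad\xi=\frac{x-z_j(t)}{\sqrt t},\quad\tau=\log t.
\end{equation}
As in the gluing method of \cite{DPMW}, the pieces are defined by their own equations. Let $\chi(\xi)$ be a smooth radial cutoff equal to $1$ for $|\xi|\leq n$ and supported in $|\xi|\leq2n$. Write $\chi_j$ for the same function in the variable $x$. Put
\[
u_j=u-\alpha_jv[f_j],\qquad\dot z_j=\frac{\int\chi_ju_jf_j}{\int\chi_jf_j},\qquad F_j(\xi,\tau)=\sqrt t\,\chi(\xi)\big(u_j(z_j+\sqrt t\xi,t)-\dot z_j\big),
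\]
and let $w_j$ solve
\begin{equation}\label{inner}
\d_\tau w_j=(\mathcal L-\alpha_j\Lambda)w_j-\div\big(\alpha_jv[w_j]w_j+F_j(G+w_j)\big),\qquad w_j|_{\tau=0}=0.
\end{equation}
Equivalently, $f_j$ diffuses and is transported, in conservation form, by $u-(1-\chi_j)(u_j-\dot z_j)$. Since $u$ is a given smooth field, this is a semilinear parabolic system for $(w_j,z_j)\in\cX\times\mathbb C$. It has a local solution that is $C^1$ in $\lambda$ and continues while $\|w_j\|_\cX\leq1$. The function $g$ defined by \eqref{decomposition} has mean zero, vanishes at $t=1$, and solves
\begin{equation}\label{outer}
\d_tg+u\cdot\grad g-\Delta g=-\div h,\qquad h=\sum_j\alpha_j\Per\big((1-\chi_j)(u_j-\dot z_j)f_j\big).
\end{equation}

The choice of $\dot z_j$ means that $\int F_j(G+w_j)=0$. So the integral and the first moments of $w_j$ remain zero, and we can write $w_j=w_j^0+w_j^\perp$ with $w_j^0$ radial and $w_j^\perp\in\cX_\perp$.

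\begin{proposition}\label{viscous}
The centers $z_j(t,\lambda)$ form a vortex family. As long as they are separated, $\|w_j\|_\cX\leq\Gamma^{-1/2}$ and $\|g\|_2\leq e^{-cn^2}$.
\end{proposition}

\begin{proof}
We work on any interval $[1,T_1]$ on which the centers are separated. Separation implies $T_1\leq9K^2b^{-4}\leq e^n$. In the variable $\xi$, it implies that distinct centers and their periodic copies are at distance at least $d_*=n^{-C}\sqrt\Gamma$ from each other. Call a quantity \emph{moderate} if it is at most $e^{Cn}$, and \emph{negligible} if it is at most $e^{-cn^2}$.

\emph{Step 1: linear estimates.} Let $\mu=\Gamma^{-1/24}$. With $I$ ranging over the $\tau$-intervals of length at most $\mu^6$, define
\[
\|w\|_*=\sup_\tau\|w\|_\cX+\sup_I\|w\|_{L^2(I;\cY)},\qquad\|\mathcal S\|_\sharp=\sup_I\|\mathcal S\|_{L^2(I;\cY^*)}.
\]
If $\d_\tau w=(\mathcal L-\alpha_j\Lambda)w+\mathcal S$, then
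\begin{equation}\label{linear}
\begin{aligned}
\|w\|_*&\lesssim\|w(0)\|_\cX+\|\mathcal S\|_\sharp&&\text{if }w\in\cX_\perp,\\
\|w\|_*&\lesssim\|w(0)\|_\cX+\mu^{-3}\|\mathcal S\|_\sharp&&\text{if $w$ is radial with mean zero.}
\end{aligned}
\end{equation}
Indeed, (O1) gives $\frac d{d\tau}\|w\|_\cX^2+c\|w\|_\cY^2\lesssim\|\mathcal S\|_{\cY^*}^2$. This proves the second bound, and it proves the first on a single interval $I$. Since $|\alpha_j|\geq\Gamma/n$, (O2) shows that the semigroup has norm at most $\frac12$ on $\cX_\perp$ at time $\mu^6=\Gamma^{-1/4}$. Summing a geometric series gives the first bound.

We also use
\begin{equation}\label{bilinear}
\|\div(Fw)\|_\sharp\lesssim\mu^2\|F\|_{L^\infty_\tau L^6_\xi}\|w\|_*,\qquad\|v[w]\|_6\lesssim\|w\|_{3/2}\lesssim\|w\|_\cX.
\end{equation}
The first of these follows from $\|G^{-1/2}w\|_3\lesssim\|w\|_\cX^{2/3}\|w\|_\cY^{1/3}$ and H\"older's inequality in $\xi$ and $\tau$. Below, a norm written without the index $j$ is the maximum over $j$. We make the bootstrap assumption $\|w\|_*\leq\Gamma^{-1/2}$.

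\emph{Step 2: the outer part.} By the maximum principle for $\omega$, $\|u\|_\infty$ is moderate. So are $|\dot z_j|$, $\|f_j\|_{L^1\cap L^2}$, and $\|v[f_j]\|_q$ for $2<q<\infty$. In the heat equation for $f_j$, the flux is therefore moderate in $L^\infty_tL^{7/4}_x$. Duhamel's formula shows that $\|f_j\|_6$ is moderate. Hence so is $\|v[f_j]\|_\infty$, and a second application gives the same for $\|f_j\|_\infty$.

Because of the Gaussian weight, $\Per|(1-\chi_j)f_j|$ is negligible in $L^2$. Hence $h$ is negligible in $L^2$. The energy estimate for \eqref{outer} does not involve the size of $u$, and shows that $g$ is negligible in $L^\infty_tL^2_x$. By \eqref{decomposition}, $\|g\|_\infty$ is moderate. By interpolation, $g$ and $(1-\chi_j)f_j$ are also negligible in $L^\infty_t(L^3_x\cap L^6_x)$.

\emph{Step 3: the field acting on a core.} For $|\xi|\leq2n$ and $x=z_j+\sqrt t\xi$, write $\sqrt t\,u_j(x)=V_j(\xi)+E_j(\xi)$, where
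\[
V_j(\xi)=\sqrt t\,\Gamma\Big(\sum_{l\neq j}\frac{i\gamma_l}{\bar x-\bar z_l}+\Phi(x)\Big).
\]
Since $\sum\gamma_l=0$, this field is divergence-free and curl-free. By separation,
\[
|\grad^mV_j|\leq n^C\Gamma^{(1-m)/2}\qquad(0\leq m\leq3).
\]
To estimate $E_j$, cut each $G+w_l$ at radius $d_*/4$. The tails and $g$ contribute negligible amounts in $L^6$. By the mean value property, each truncated Gaussian acts as a point vortex. Since $w_l$ has mean zero, it contributes $O(\Gamma d_*^{-2}\|w_l\|_\cX)$. This includes the action of $w_j$ through $\mathcal R$.

The remainder in \eqref{pv} is $r_j=\sqrt t\dot z_j-V_j(0)$. By the mean value property again,
\begin{equation}\label{rj}
r_j\int\chi(G+w_j)=\int\chi\,(V_j-V_j(0))\,w_j+\int\chi E_j(G+w_j).
\end{equation}
Since $F_j=\chi(V_j-V_j(0))+\chi(E_j-r_j)$, we obtain
\begin{equation}\label{field}
\|\chi E\|_{L^\infty L^6}+\sup|r|\leq n^C\|w\|_*+e^{-cn^2},\qquad\|F\|_{L^\infty L^6}\leq n^C.
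\end{equation}

\emph{Step 4: the cores.} Put $M_0=\Gamma\|w^0\|_*$ and $M_\perp=\Gamma\|w^\perp\|_*$. A radial function times a divergence-free field has no flux through any circle. So the radial part of the source in \eqref{inner} is the radial part of $-\div((\alpha_jv[w_j^\perp]+F_j)w_j^\perp)$. By \eqref{linear}--\eqref{field},
\begin{equation}\label{M0}
M_0\leq n^C\mu^{-1}(1+M_\perp)M_\perp.
\end{equation}

For the non-radial part, we first remove the strain, as in \cite{G11}. By Taylor expansion,
\[
V_j-V_j(0)=\grad^\perp Q_j+O(n^C\Gamma^{-1})\qquad\text{on }\{|\xi|\leq2n\},
\]
where $Q_j$ is a sum of homogeneous harmonic polynomials of degrees $2$ and $3$. Its coefficients and their $\tau$-derivatives are at most $n^C$, because $\sqrt t|\dot z_l|\leq n^C\sqrt\Gamma$. By (O3), there is $W_j\in\cX_\perp$ with
\[
\alpha_j\Lambda W_j=-\grad^\perp Q_j\cdot\grad G,\qquad\|W_j\|_\cY+\|\d_\tau W_j\|_\cY\leq n^C\Gamma^{-1}.
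\]
In the equation for $w_j^\perp-W_j$, the term $\div(\chi(V_j-V_j(0))G)$ is replaced by terms of size $n^C\Gamma^{-1}$ in $\cY^*$. We estimate the other terms by \eqref{bilinear} and \eqref{field}, using $v[w_j^0]\cdot\grad w_j^0=0$. This gives
\[
M_\perp\leq n^C+n^C\mu^2(1+M_\perp)(M_\perp+M_0)\leq n^C+n^C\mu(1+M_\perp)^3.
\]
The quantity $M_\perp$ is continuous in $T_1$ and vanishes when $T_1=1$. If $a'$ is large, it follows that
\begin{equation}\label{cores}
M_\perp\leq n^C,\qquad M_0\leq n^C\mu^{-1}.
\end{equation}
Thus $\|w\|_*\leq\Gamma^{-9/10}$, which closes the bootstrap. With \eqref{field}, this also gives the first bound in \eqref{remainder}.

\emph{Step 5: the derivative in $\lambda$.} Primes denote $\d_\lambda$, taken at fixed $\xi$ for $w_j,V_j,E_j,F_j$ and at fixed $x$ for $u,u_j,f_j,g,h$. Let
\[
\mathcal D=\sup_{t\leq T_1}\max_l|z_l'(t)|/\sqrt t,\qquad N_0=\|(w^0)'\|_*,\qquad N_\perp=\|(w^\perp)'\|_*,
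\]
and put $\Sigma=\mathcal D+N_0+N_\perp+\|g'\|_{L^\infty L^2}$.

The function $g'$ solves \eqref{outer} with $h'+u'g$ in place of $h$. By Step 2 and the Calder\'on--Zygmund inequality, $\grad v[f_j]$ is moderate in $L^6$. So $\dot z_j'$, and the $L^6$ norms of $u'$ and $u_j'$ over any period, are at most a moderate multiple of $\Sigma$. In $h'+u'g$ these quantities multiply $g$ or $(1-\chi_j)f_j$, which are negligible in $L^2\cap L^3$. The remaining terms of $h'$ are moderate bounded fields times $((1-\chi_j)f_j)'$. This last factor involves only $G$, $w_j$, their gradients, and $w_j'$, all on $\{|\xi|\geq n\}$. In $L^2_{t,x}$ it is at most a negligible multiple of $\Sigma$. The energy estimate now gives
\[
\|g'\|_{L^\infty L^2}\leq e^{-cn^2}(\mathcal D+N_0+N_\perp).
\]

Next we differentiate Step 3. Moving the centers costs one derivative of the kernel, so $|\grad V_j'|\leq n^C\Gamma^{-1/2}\mathcal D$. The same applies to the truncated $w_l$. Translating the tails or $g$ costs one derivative of their velocity fields, and these derivatives are negligible in $L^6$ by Step 2. Together with \eqref{rj}, this gives
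\begin{equation}\label{field'}
\|F'\|_{L^\infty L^6}+\sup|r'|\leq n^C(N_0+N_\perp+\Gamma^{-1/2}\mathcal D).
\end{equation}
Finally we differentiate \eqref{inner}. The cancellations used in Step 4 persist, so \eqref{linear}, \eqref{bilinear}, and \eqref{cores} yield
\begin{align*}
N_0&\leq n^C\mu^{-1}\big(N_\perp+\Gamma^{-1}\|F'\|_{L^\infty L^6}\big),\\
N_\perp&\leq n^C\mu^2\big(\mu^{-1}N_\perp+N_0+\|F'\|_{L^\infty L^6}\big).
\end{align*}
Insert \eqref{field'} in both, and then substitute the first inequality into the second. The coefficient of $N_\perp$ on the right is at most $n^C\mu$, so it can be absorbed. We get $N_0+N_\perp\leq n^C\mu^{-1}\Gamma^{-1/2}\mathcal D$. Then \eqref{field'} gives $|r'|\leq n^C\Gamma^{-11/24}\mathcal D\leq\Gamma^{-1/3}\mathcal D$, which is the second bound in \eqref{remainder}.
\end{proof}

\subsection{Final estimates}\label{final}

\begin{proof}[Proof of Theorem~\ref{main}]
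Apply Proposition~\ref{steering} to the vortex family of Proposition~\ref{viscous}, and let $u$ be the resulting solution. Let $T_1\sim K^2$ be the first time at which $R_2=L$. Set $A=n\Gamma$.

We first compute the initial energy. Near the origin, the Green's function of the torus is $-\frac1{2\pi}\log|x|$ plus a constant plus a smooth function of $x/L$. In \eqref{omega1}, the Gaussians have unit width, are far apart, and lie within distance $O(L/K)$ of the origin. Distinct Gaussians contribute $4\pi\Gamma^2H(1)$ through the logarithm, up to a negligible error, and their self-energies total $O(n\Gamma^2)$. By neutrality, the rest of the Green's function contributes $O(A^2/K)$. By \eqref{H}, $H(1)=\frac{n^2}4\log3+O(n\log n)$. Since the energy is non-increasing,
\begin{equation}\label{energy}
\|u(t)\|_2^2\leq\|u(1)\|_2^2=(\pi\log3+o(1))A^2.
\end{equation}

Write $U=\grad^\perp\psi$ with $\psi$ radial, Lipschitz, and compactly supported. Let $U_t=R_2^{-1}U(\cdot/R_2)$ for $t\in[1,T_1]$. The cores have width $\sqrt t=o(R_2)$. So \eqref{decomposition} and the two propositions give
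\begin{align*}
\int u(t)\cdot U_t&=-\int\omega(x,t)\psi(x/R_2)\,dx=-\sum_j\alpha_j\psi(z_j/R_2)+o(A)\\
&=-2\pi A\Big(\psi\big(\sqrt{1/2}\big)-2\psi(1)+\psi\big(\sqrt{3/2}\big)\Big)+o(A)=(\pi\log3+o(1))A.
\end{align*}
Since $\|U_t\|_2^2=\pi\log3$, expanding the square and using \eqref{energy} gives $\|u(t)-AU_t\|_2=o(A)$, uniformly on $[1,T_1]$.

The field $Lu(Lx,1+L^2t)$ solves \eqref{nse} on $\T^2$. It satisfies \eqref{profile} with
\[
\ell(t)=R_2(1+L^2t)/L,\qquad T=(T_1-1)/L^2.
\]
The properties of $\ell$ and $T$ follow from $R_2(1)=L/K$ and $R_2(t)^2\sim\kappa t$.

After this rescaling, the initial vorticity is a sum of Gaussians of width $1/L$, centered within $2/K$ of the origin. Their total mass is zero and their total variation is $O(A)$. Hence
\[
\|P_N\omega^0\|_1\lesssim A\min\{N/K,L/N\}.
\]
Bernstein's inequality gives $\|P_Nu^0\|_q\lesssim N^{1-2/q}\|P_N\omega^0\|_1$. Since $A$, $\kappa$, and $L/K$ are fixed powers of $n$, this proves \eqref{data}.
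\end{proof}

\section{Proof of Corollaries~\ref{threshold} and \ref{exponential}}\label{corollaries}

\begin{proof}[Proof of Corollary~\ref{threshold}]
For the first part, fix a smooth $\phi$ with $\int U\cdot\phi=1$, and apply Theorem~\ref{main} with $\delta=(2\|\phi\|_2)^{-1}$. Then $\int u(T)\cdot\phi\geq A/2\to\infty$, and $T\to0$. If $s<\frac2q-1$, then \eqref{data} gives
\[
\|u^0\|_{B^s_{q,1}}\leq(\log K)^{C_0}\sum_NN^{s+1-\frac2q}\min\{N/K,K/N\}\to0.
\]
The logarithmic norm is $O(1/\log K)$ by \eqref{data} with $q=2$. For $d\geq3$, extend the solutions to be independent of the other coordinates, with zero extra components. This changes the norms only by constants.

For the second part, the case $q=2$ is the energy inequality. Let $q>2$ and $M=\|u^0\|_{B^s_{q,\infty}}$. Choose $\theta\in(0,1)$ so small that $(1-\theta)(q-2)+sq>0$. Split each $P_Nu^0$ at the height $c_0N^{1-\theta}$. The large part has squared $L^2$ norm at most
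\[
(c_0N^{1-\theta})^{2-q}N^{-sq}M^q.
\]
Apply the Leray projection and a fattened projection to frequency $N$ to both parts, and sum over $N$. This gives $u^0=v^0+w^0$, where both fields are smooth and divergence-free, and
\[
\|v^0\|_{B^{-1+\theta}_{\infty,\infty}}\leq Cc_0,\qquad\|w^0\|_2\leq C(c_0)M^{q/2}.
\]
If $c_0$ is small, the usual contraction argument gives a solution $v$ on $[0,1]$ with data $v^0$ and $\|v(t)\|_\infty\leq t^{-(1-\theta)/2}$. So $v$ is bounded in $L^2_tL^\infty_x$, and by Duhamel's formula also in $L^\infty_tH^{-1}$. The difference $w=u-v$ obeys $\frac d{dt}\|w\|_2^2\leq\|v\|_\infty^2\|w\|_2^2$. This proves \eqref{E}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{exponential}]
The upper bound is a standard energy estimate. Test \eqref{nse} against $|\grad|^{-1}u$ and use $\dot H^{1/2}\subset L^4$:
\[
\tfrac12\tfrac d{dt}\|u\|_{\dot H^{-1/2}}^2+\|u\|_{\dot H^{1/2}}^2\leq\|u\|_4\|\grad u\|_2\||\grad|^{-1}u\|_4\lesssim\|u\|_{\dot H^{1/2}}\|\grad u\|_2\|u\|_{\dot H^{-1/2}}.
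\]
We conclude by Young's and Gr\"onwall's inequalities, since $2\int_0^\infty\|\grad u\|_2^2\,dt\leq\|u^0\|_2^2$.

For the solutions in the previous proof, $\|u(T)\|_{\dot H^{-1/2}}\gtrsim A$. By \eqref{data}, $\|u^0\|_{\dot H^{-1/2}}\lesssim(\log K)^{C_0}K^{-1/2}$ and $\|u^0\|_2\lesssim(\log K)^{C_0}$. So the norm grows by a factor at least $K^{1/3}$, which exceeds $\exp(\|u^0\|_2^c)$ for $c=1/(2C_0)$ and large $K$.
\end{proof}

\appendix

\section{Scattering angle and rigidity of the rings}\label{appendix}

\begin{proof}[Proof of Lemma~\ref{scattering}]
Put $q=|\gamma\beta||p|^2/|\zeta|^2$. From \eqref{model},
\[
\dot\sigma=1+2q,\qquad(\log|p|)^{\boldsymbol\cdot}=\frac{2q\sigma}{|\zeta|^2}=-\dot q,\qquad(\arg p)^{\boldsymbol\cdot}=\sgn\gamma\,\frac q{|\beta|}\,\frac{\sigma^2-\beta^2}{\sigma^2+\beta^2}.
\]
Hence $|p|=e^{-q}$. Write $\sigma=|\beta|s$ and $m=|\gamma/\beta|$. Then $q$ is determined by
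\[
qe^{2q}=\frac m{1+s^2}.
\]
In particular $|p|$ is bounded below and tends to $1$ at both ends, and
\[
\Theta=\sgn\gamma\int_\R\frac q{1+2q}\,\frac{s^2-1}{s^2+1}\,ds.
\]
Since $m\,\d_mq=q/(1+2q)$, we have
\[
\sgn\gamma\;m\,\d_m\Theta=\int_\R\frac q{(1+2q)^3}\,\frac{s^2-1}{s^2+1}\,ds.
\]
The integrand is at least $-1$ for $|s|\leq1$ and is non-negative elsewhere. For large $m$ it is $\gtrsim1$ on $\sqrt m\leq|s|\leq2\sqrt m$, where $q\sim1$. The integral is therefore $\gtrsim\sqrt m$. So $\Theta$ has non-zero derivative for small $|\beta|$ and is unbounded as $\beta\to0$, which provides the interval $B_\gamma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{rigidity}]
Let $\delta\geq0$ be such that $\langle\eta,D_E\rangle\geq-\delta\epsilon^2b$ for every link. We must show that $|\eta|\leq n^C\delta$. The sum of $D_E$ over the $n$ rotations of a link is a polygon configuration, and so is orthogonal to $\eta$. Therefore $|\langle\eta,D_E\rangle|\leq n\delta\epsilon^2b$ for every link. In terms of $\xi_j=-i\eta_j/\gamma_j$, this says
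\[
\Big|\re\Big(\overline{(\xi_j-\xi_l)}\,\frac{z_j^\circ-z_l^\circ}{|z_j^\circ-z_l^\circ|}\Big)\Big|\leq n\delta\qquad\text{for every link }\{j,l\}.
\]
That is, $\xi$, regarded as a velocity field on the vertices, stretches each link at a rate at most $n\delta$.

Triangulate the two bands between adjacent polygons, using the sides of the polygons and links of angular width $O(1/n)$. There are $4n$ triangles. Each has diameter $O(1)$, and sides and area $\gtrsim1/n$. On each triangle, $\xi$ is therefore within $n^C\delta$ of an infinitesimal rigid motion. The motions of two triangles with a common side differ by at most $n^C\delta$. Any two triangles are joined by a chain of at most $4n$ such steps, and the differences add. So there are $c\in\mathbb C$ and $\theta\in\R$ with $\xi_j=c+i\theta z_j^\circ+O(n^C\delta)$ for all $j$. Equivalently,
\[
\eta_j=ic\gamma_j-\theta\gamma_jz_j^\circ+O(n^C\delta).
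\]
Orthogonality to polygon configurations gives $|\theta|\leq n^C\delta$. Multiplying by $\gamma_j$ and summing gives $6n|c|\leq|\eta|+n^C\delta$. Therefore
\[
|\eta|\leq\sqrt{6n}\,|c|+n^C\delta\leq(6n)^{-1/2}|\eta|+n^C\delta,
\]
and the lemma follows.
\end{proof}

\end{document}
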